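# Rational curves in affine varieties and Liouville embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth affine variety of nonnegative logarithmic Kodaira dimension. We consider the numbers of rational curves of fixed modulus which pass through a general point of $X$ and meet a normal crossings boundary with prescribed multiplicities. We prove that under any Liouville embedding of affine varieties these numbers transform by an integer matrix, acting on one contact point at a time. No condition is imposed on the first Chern class or on the spheres in the compactifications. Applications include: (a) monotonicity and symplectic invariance of the logarithmic Kodaira dimension, in every dimension and for all nonnegative values, for varieties whose Iitaka fibres contain open tori, and (b) an expression for all of these numbers as constant terms of integral Laurent polynomials when $X$ contains an exact Lagrangian torus. The main tool is an integer count of pseudoholomorphic curves with poles, which needs no virtual techniques.

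## 1. Introduction

A smooth complex affine variety has a canonical Liouville structure, and a basic problem is to decide how much of the algebraic geometry at infinity this structure remembers. Ganatra and Pomerleano [GP] showed that symplectic cohomology is built from the strata of a normal crossings compactification, and computed it when certain rational curves are absent or cancel. In the opposite direction, McLean [Mc] used rational curves to study whether the logarithmic Kodaira dimension $\bar\kappa$ is a symplectic invariant. He proved this for acyclic surfaces and obtained partial results for threefolds.

This paper shows that the Liouville structure controls actual numbers of rational curves, of all degrees. Let $X$ be a smooth affine $n$-fold with $\bar\kappa(X)\ge0$. Write $X=M\setminus D$, where $M$ is smooth and projective and $D=\bigcup D_j$ is a simple normal crossings divisor supporting a very ample divisor $\sum\kappa_jD_j$ with all $\kappa_j>0$. A *type* $v$ is a vector $(v_j)$ of nonnegative integers, together with a connected component $Z_v$ of the open stratum indexed by its support. Its *weight* is $w(v)=\sum\kappa_jv_j$. Types index the standard basis of the Stanley–Reisner ring of [GP]. A holomorphic arc which is not contained in $D$ has a type at each point, given by its contact orders and its centre.

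For general points $z_1,\dots,z_k\in\mathbb C$ and $p\in X$, set
$$N_X(v_1,\dots,v_k)=\#\{u:\mathbb P^1\to M\mid u(\infty)=p,\ u^{-1}(D)\subset\{z_1,\dots,z_k\},\ u\text{ has type }v_i\text{ at }z_i\}.$$
These numbers are finite. When $X$ is log Calabi–Yau they are the counts in the Frobenius structure conjecture of Gross, Hacking and Keel [GHK], summed over curve classes. They underlie the mirror constructions of Keel–Yu and Gross–Siebert [KY, GS, J].

If $X'$ is another smooth affine $n$-fold, we write $X'\rightsquigarrow X$ when a Liouville domain for $X'$ admits, after rescaling, an exact symplectic embedding into $X$.

**Theorem 1.1** (Theorem 4.3). *Suppose that $X'\rightsquigarrow X$ and that $\bar\kappa(X),\bar\kappa(X')\ge0$. There are a constant $C$ and integers $c_v^{v'}$, vanishing unless $w(v')\le Cw(v)$, such that for all $k$ and all types $v_1,\dots,v_k$,*
$$N_X(v_1,\dots,v_k)=\sum_{v_1',\dots,v_k'}c_{v_1}^{v_1'}\cdots c_{v_k}^{v_k'}\,N_{X'}(v_1',\dots,v_k').\tag{1.1}$$

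The proof has three ingredients.

First, we use almost complex structures which depend on the domain and are integrable near the contact points. Bubbles at those points may be obstructed and multiply covered. We discard them and keep only the limiting map away from the poles. A version of Drinfeld's theorem on arc spaces shows that the resulting boundary has real codimension two.

Second, we compare the count with $N_X$ by colliding the contact points and rotating the domain by a root of unity of large prime order. This avoids deforming the almost complex structure at the point constraint, where compactness could fail.

Third, we compare the count with $N_{X'}$ by stretching. It factors into local contributions because the type of a curve through a general point cannot jump under local deformations. We prove this with a pluricanonical form and Hartogs' theorem.

### 1.1. Logarithmic Kodaira dimension

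A *torus fibration of rank $\tau$* on $X$ consists of a dense open set $U\subset X$ and a morphism $U\to B$ which becomes a trivial $(\mathbb C^*)^\tau$-bundle on a finite étale cover of $B$.

**Theorem 1.2** (Theorem 5.2). *Suppose that $\bar\kappa(X)\ge0$ and that $X$ has a torus fibration of rank $\tau$. Then every smooth affine $X'\rightsquigarrow X$ satisfies $\bar\kappa(X')\le n-\tau$.*

We say that $X$ has *toric Iitaka fibres* if $\bar\kappa(X)\ge0$ and one can take $\tau=n-\bar\kappa(X)$. This class is closed under products, and it contains:

- all smooth very affine varieties [I];
- all smooth affine varieties with $\bar\kappa\ge n-1$;
- all smooth affine varieties with $\bar\kappa=0$ containing an open torus, such as smooth affine cluster varieties.

**Corollary 1.3.** *If $X$ has toric Iitaka fibres and $X'\rightsquigarrow X$, then $\bar\kappa(X')\le\bar\kappa(X)$. Two varieties with toric Iitaka fibres which are symplectomorphic, or biholomorphic, have the same logarithmic Kodaira dimension.*

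We do not prove the invariance of $\bar\kappa$ for arbitrary affine varieties. Theorem 1.1 holds without the torus hypothesis, but we do not know how to extract $\bar\kappa(X)$ from the numbers $N_X$ in general. Corollary 5.3 treats a case in which the Iitaka fibres have smooth boundary.

### 1.2. Exact Lagrangian tori

An exact Lagrangian torus in $X$ gives $(\mathbb C^*)^n\rightsquigarrow X$. The types of a toric compactification of $(\mathbb C^*)^n$ form the lattice $\mathbb Z^n$, and the count is $1$ or $0$ according as the types sum to zero or not. Theorem 1.1 therefore specializes as follows.

**Corollary 1.4.** *If $\bar\kappa(X)\ge0$ and $X$ contains an exact Lagrangian torus, there are Laurent polynomials $\vartheta_v\in\mathbb Z[y_1^{\pm1},\dots,y_n^{\pm1}]$ such that $N_X(v_1,\dots,v_k)$ is always the constant term of $\vartheta_{v_1}\cdots\vartheta_{v_k}$.*

### 1.3. Comparison with other methods

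The closest precedent for Theorem 1.1 is Tonkonog's theorem [T] that the potential of a monotone Lagrangian torus computes the quantum period. Corollary 1.4 is an analogue for arbitrary contact orders and compactifications. McLean [Mc] and Ganatra–Siegel [GSi] transport curves through a point into a Liouville subdomain to obstruct symplectomorphisms and embeddings. Our stretching follows McLean's.

The log PSS moduli spaces of [GP] impose the same tangency conditions as ours. Sphere bubbles are controlled there by energy or by hypotheses on $(M,D)$. Pomerleano [P] treats them for log Calabi–Yau and log nef pairs, using stabilizing divisors.

Our finite-dimensional model is an analytic form of Drinfeld's [D]. Budur [B] uses Drinfeld's theorem to turn closures of contact loci into cycles, in an algebraic counterpart of symplectic cohomology. For log Calabi–Yau varieties he also proves the case $v=0$ of our Lemma 2.4. Semi-infinite cycles in Floer theory appear in [L]. Our rotation argument is a finite-order version of the localization principle for equivariant symplectic cohomology [Z]. Isolating the curves inside an open torus by a divisor class, as in §5, is an idea of Keel and Yu [KY].

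### 1.4. Overview of paper

In §2 we study loops which bound meromorphic discs. In §3 we define the counts and establish compactness. In §4 we evaluate one count in two ways, which proves Theorem 1.1. The applications to $\bar\kappa$ are in §5.

### Conventions

Varieties are connected. We embed $M\subset\mathbb P^m$ so that the hyperplane at infinity cuts out $\sum\kappa_jD_j$. Then $X\subset\mathbb C^m$ is closed, and $w(v)$ is the pole order of an arc of type $v$. We arrange that $0\notin X$.

Put $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$, $\varphi=|\cdot|^2$ and $\lambda=d^c\varphi$. Up to exact symplectomorphism, $(X,\lambda)$ depends only on the complex manifold $X$ [EG]. We write $T_{\log}=T_M(-\log D)$, and $J$ for the complex structure of $M$. Primes denote the corresponding objects for $X'$.

## 2. Meromorphic loops

This section shows that loops with poles of bounded order have a finite-dimensional analytic model. It then shows that the loops on a curve through a general point lie in the closure of no other type.

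### 2.1. A finite-dimensional model

Let $H=H^{3/2}(S^1,\mathbb C)$, and let $\mathcal O\subset H$ be the subalgebra of functions extending holomorphically over the unit disc. The loops in $X$ form a separable complex Hilbert manifold $\mathcal LX\subset H^m$. A general linear projection $x:X\to\mathbb C^n$ is étale along any given loop, and so provides a chart with values in $H^n$.

A complex submanifold of $\mathcal LX$ is *polarized* if, in such a chart, its tangent spaces are commensurable with $\mathcal O^n$. It then has a locally constant *relative dimension*. We only compare relative dimensions within one chart.

Let $C_v\subset\mathcal LX$ consist of the loops bounding a holomorphic disc $u$ in $M$ with $u^{-1}(D)\subset\{0\}$ and type $v$ at $0$. Holomorphic discs are unobstructed and their jets can be varied freely. Hence $C_v$ is a polarized submanifold, whose tangent space consists of the holomorphic sections of $u^*T_{\log}$. The same holds with several poles at fixed points.

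The manifold $C_v$ is connected. Indeed, one can shrink a disc into a coordinate chart, deform it to a monomial disc, and use the connectedness of $Z_v$.

Fix $N\ge1$ and distinct points $z_1,\dots,z_k$. For small $\sigma\in\mathbb C$ put $P_\sigma=\prod(z-\sigma z_i)^N$ and
$$\mathcal P=\{(\sigma,\gamma)\in\mathbb C\times\mathcal LX\mid P_\sigma\gamma\in\mathcal O^m\}.$$
When $k=1$ and $z_1=0$, we drop $\sigma$ and write $\mathcal P_N$.

**Lemma 2.1.** *Locally, $\mathcal P$ is a product $Y\times\mathcal B$ of a finite-dimensional analytic set and a ball in $\mathcal O^n$. The parameter $\sigma$ and the types at the poles depend only on the first factor, and each locus of constant type is a finite Boolean combination of analytic sets. For a submanifold $S\subset Y$, the submanifold $S\times\mathcal B$ is polarized, of relative dimension $\dim S$ plus a constant independent of $S$.*

*Proof.* Work near $(\sigma_0,\gamma_0)$. Choose linear coordinates $(x,y)\in\mathbb C^n\times\mathbb C^{m-n}$, and polynomials $F=(F_1,\dots,F_{m-n})$ of degree at most $a$ vanishing on $X$, such that $\det\partial_yF\ne0$ along $\gamma_0$. Put
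$$(\xi,\eta)=P_\sigma\cdot(x,y),\qquad G(\xi,\eta)=P_\sigma^a\,F(\xi/P_\sigma,\eta/P_\sigma).$$
Then $G$ is a polynomial, and locally $\mathcal P$ is the set of $(\sigma,\xi,\eta)\in\mathbb C\times\mathcal O^m$ with $G=0$.

Let $q$ be the monic polynomial with the same zeros in the disc as $P_\sigma\det\partial_\eta G$. Its degree $e$ is locally constant. Its coefficients are given by contour integrals, so they depend holomorphically on $(\sigma,\gamma)$. The matrix $A=q\,(\partial_\eta G)^{-1}$ has entries in $\mathcal O$.

Fix $L\ge3$. At a point of $\mathcal P$, Taylor expansion turns the equation $G(\xi+q^Lb,\eta+q^{L-1}c)=0$ into
$$c+A(\partial_\xi G)b+q^{L-2}A\,Q(b,c)=0,$$
where $Q$ vanishes to second order. For small $b\in\mathcal O^n$ this has a unique small solution $c\in\mathcal O^{m-n}$, uniformly near $(\sigma_0,\gamma_0)$. Thus $\mathcal P$ is invariant under $\xi\mapsto\xi+q^Lb$, and this operation does not change $q$.

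The type at a pole is a constructible condition on a jet of $P_\sigma\gamma$ of bounded order. Since $P_\sigma$ divides $q$, the operation also preserves types once $L$ is large.

Let $Y\subset\mathcal P$ be the set on which $\xi-\xi_0$ is a polynomial of degree less than $Le$. It is cut out of a finite-dimensional ball by the negative Fourier coefficients of $\eta$, so it is analytic. Division of $\xi-\xi_0$ by $q^L$ shows that the operation above identifies $Y\times\mathcal B$ with a neighbourhood in $\mathcal P$. The last assertion follows because $q^L\mathcal O^n$ is complementary to the polynomials of degree less than $Le$. ∎

Call $\gamma\in C_v\cap\mathcal P_N$ *$N$-good* if a neighbourhood of $\gamma$ in $\mathcal P_N$ lies in $C_v$.

**Corollary 2.2.** *Fix the points $z_i$ and the types involved. There is a countable family of polarized submanifolds of $\mathcal LX$ with properties (a) and (b).*

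*(a) If $\gamma_j\in C_v$ converge to $\gamma\notin C_v$, and $C_v$ has relative dimension $d$ at each $\gamma_j$, then $\gamma$ lies on a member of relative dimension at most $d-1$.*

*(b) Suppose that $\gamma_j$ has type $v_i$ at $\sigma_jz_i$, where $0\neq\sigma_j\to0$, and that the manifold of such loops has relative dimension $d$ at $\gamma_j$. Then any limit of the $\gamma_j$ lies on a member of relative dimension at most $d$.*

*Moreover, the $N$-good loops form an open subset of $C_v$ which is connected or empty.*

*Proof.* Cover $\mathcal P$ by countably many of the charts of Lemma 2.1. In each one, split the locus of the given types into pure-dimensional parts. The frontier of each part lies in an analytic set of smaller dimension, which we stratify by manifolds. This proves (a). It also proves (b), since letting $\sigma$ vary adds at most one to the dimension.

The loops of $C_v$ which are not $N$-good are those in the closure of $\mathcal P_N\setminus C_v$. They form an analytic subset of the connected manifold $C_v$, which proves the last claim. ∎

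### 2.2. Curves through a general point

Assume that $\bar\kappa(X)\ge0$, and choose $0\ne\Omega\in H^0(M,a(K_M+D))$. Fix distinct points $z_i\in\mathbb C$. By a *curve through $p$* we mean a morphism $u:\mathbb P^1\to M$ with $u(\infty)=p$ and $u^{-1}(D)\subset\{z_1,\dots,z_k\}$.

**Lemma 2.3.** *For almost every $p$, every curve $u$ through $p$ has $u^*T_{\log}$ trivial and $u^*\Omega$ nowhere zero. There are finitely many curves through $p$ of given types. Each extends uniquely to a holomorphic family $u_p$ of the same types as $p$ varies. No nonconstant polynomial map $\mathbb C\to X$ passes through $p$.*

*Proof.* The maps of given types, with $u(\infty)$ unconstrained, form a scheme of finite type. Its tangent and obstruction spaces are $H^0(u^*T_{\log})$ and $H^1(u^*T_{\log})$. Stratify these schemes by smooth varieties. Take $p$ to be a regular value of evaluation at $\infty$ on every stratum, with $\Omega(p)\ne0$.

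Then $u^*T_{\log}$ is generated at $\infty$ by global sections, so its summands have nonnegative degree. Its total degree is nonpositive because $u^*\Omega\neq0$. Hence it is trivial, $u^*\Omega$ has no zeros, and evaluation is étale at $u$. Finally, the reparametrizations of a nonconstant curve with a single pole would contradict finiteness. ∎

**Lemma 2.4.** *For almost every $p$, the restriction of any curve through $p$ to a circle centred at $z_i$, whose closed disc contains no other $z_j$, is $N$-good for every $N$ at least its pole order.*

*Proof.* Goodness on a small circle implies goodness on a larger one. It is therefore enough to treat countably many radii, countably many $N$, and countably many local families $u_p$. We take $z_i=0$ and radius $1$, and let $v$ be the type at $0$.

The set of $p$ for which the loop of $u_p$ is not $N$-good is analytic. Suppose that it contains an open set. In the model of Lemma 2.1, we then have a holomorphic map $p\mapsto y(p)$ into an irreducible component $Y_1$ of $Y$ whose general point is not of type $v$. After shrinking the open set, lift this map to a resolution of $Y_1$, and translate the lift in a general direction in local coordinates. This gives a family of discs $\Gamma(s,p,z)$ such that:

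- $z^N\Gamma$ is holomorphic;
- $\Gamma(0,p,\cdot)=u_p$;
- $\Gamma(s,p,\cdot)$ does not have type $v$ for general $(s,p)$.

Outside a set of codimension two, $\Gamma$ is a holomorphic map to $M$ with $\Gamma^{-1}(D)\subset\{z=0\}$. By Hartogs' theorem, $\Gamma^*\Omega$ is therefore everywhere a holomorphic section of $\operatorname{Sym}^a\Omega^n(\log\{z=0\})$. Expand it in the frame given by $ds$, $dp_j$ and $dz/z$. Let $h$ be the coefficient of $(dp)^a$, where $dp=dp_1\wedge\dots\wedge dp_n$.

At $s=0$ the sections $\partial_{p_j}u_p$ trivialize $u_p^*T_{\log}$. Thus $h(0,p,z)$ is nonzero and independent of $z$, and $h$ is a unit near $s=z=0$. There, for $z\ne0$, we can write
$$\partial_s\Gamma=\sum_j\alpha_j\,\partial_{p_j}\Gamma .$$
By Cramer's rule, $\pm a\,h\,\alpha_j$ is the coefficient in $\Gamma^*\Omega$ of
$$(dp)^{a-1}\cdot(ds\wedge dp_1\wedge\dots\widehat{dp_j}\dots\wedge dp_n).$$
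So $\alpha_j$ extends holomorphically across $z=0$. Integrating $\partial_s-\sum\alpha_j\partial_{p_j}$ gives
$$\Gamma(s,p,z)=u_{\tilde p(s,p,z)}(z),$$
with $\tilde p$ holomorphic near $s=z=0$. The map $(p,z)\mapsto u_p(z)$ is holomorphic into $M$ and pulls $D_j$ back to $v_j\{z=0\}$. Hence $\Gamma(s,p,\cdot)$ has type $v$ for all small $s$, a contradiction. ∎

We call $p$ *generic* if it satisfies Lemmas 2.3 and 2.4 and gives the general values of the counts. In particular, the constant loop at a generic point is $N$-good for every $N$.

## 3. Pseudoholomorphic curves with poles

Here we define an integer count of pseudoholomorphic curves with prescribed types. We then construct almost complex structures on $M$ which contain a large part of $X'$, and prove the estimates needed for them.

Choose a Kähler form $\omega$ on $M$ with a primitive $\theta$ on $X$, such that $\theta=d^c\log(1+\varphi)$ near $D$ and $\theta$ is a positive multiple of $\lambda$ on a given compact set. A suitable convex function of $\log\varphi$ serves as a potential. Suppose that $u:S\to M$ is holomorphic near $u^{-1}(D)$, and that this set is finite and interior to $S$. If $w$ is the total weight of the poles, then Stokes' theorem gives
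$$\int_Su^*\omega=\int_{\partial S}u^*\theta+w.\tag{3.1}$$

To keep track of homology classes, fix a closed real two-form $b$ on $M$. We give a map $u$ the weight $t^{\int u^*b}$ in the group ring $\Lambda=\mathbb Z[\mathbb R]$, and write $N_X^b$ for the weighted version of $N_X$.

### 3.1. Counts

Let $S$ be either $\mathbb P^1$ or a disjoint union of closed discs, with interior marked points $z_i$. A *datum* is a smooth family $J_z$ of $\omega$-tame almost complex structures, together with an inhomogeneous term $\nu$. We require that $J_z=J$ and $\nu=0$ outside a compact subset of $X$, and also whenever $z$ is near a marked point.

A *solution* is a map $u:S\to M$ such that $\bar\partial_{J_z}u=\nu(u)$, $u^{-1}(D)\subset\{z_i\}$, and $u$ has type $v_i$ at $z_i$. On $\mathbb P^1$ we impose $u(\infty)=p$. On discs we impose a complex Fredholm boundary condition, specified in §4.2.

Let $\Sigma$ be the complement of small discs around the $z_i$. A solution is the same as a map in $H^2(\Sigma,X)$ which satisfies the equation and the constraint above, and whose loops on the small circles lie in the $C_{v_i}$. This problem is Fredholm. Its kernel and cokernel are those of a real Cauchy–Riemann operator on $u^*T_{\log}$. In particular, they are unchanged if several $z_i$ are enclosed in one disc on which the datum is $(J,0)$.

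Deforming the operator to a complex linear one orients the problem. Replacing $C_v$ by another polarized submanifold changes the real index by twice the change in relative dimension.

Convergence of solutions means convergence in $H^2(\Sigma,X)$. A limit has poles of bounded order, but it may have different types. An open set of maps $\mathcal U$ is *isolating* for a datum if every sequence of index zero solutions in $\overline{\mathcal U}$, for data converging to the given one, has a subsequence converging to a point of $\mathcal U$.

**Lemma 3.1.** *If $\mathcal U$ is isolating, then after a small generic change of $\nu$ it contains finitely many index zero solutions, all regular. Their signed and weighted number $\#\mathcal U\in\Lambda$ is independent of the change. It is invariant under homotopies of the problem for which $\mathcal U$ remains isolating, and it is multiplicative for products of problems.*

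*Proof.* In a chart, all the loops on the small circles lie in $z^{-N}\mathcal O^n$ for a fixed $N$. With this larger boundary condition the equation is still Fredholm, and hence locally proper. The set of limits in the definition of an isolating set is compact. It follows that $\mathcal U$ remains isolating for nearby data.

By unique continuation and the Sard–Smale theorem [MS], a generic change of $\nu$, supported over any given open set meeting each component of $\Sigma$, makes all solutions regular. We may require the same when some of the $C_{v_i}$ are replaced by submanifolds from Corollary 2.2(a), and we may do this in one-parameter families.

A limit of index zero solutions which changes type solves one of these auxiliary problems, of index at most $-2$. So it does not occur, even in a generic path. The index zero solutions therefore form a compact oriented $0$-manifold, and a generic path gives a compact oriented cobordism. In a product of total index zero, a factor of negative index is empty, so only factors of index zero contribute. ∎

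### 3.2. Stretching

From now on $X'\rightsquigarrow X$, and both varieties have $\bar\kappa\ge0$. Thus $\{\varphi'\le R_0\}$ embeds in $X$ by a map $\iota$, where $R_0$ exceeds all critical values of $\varphi'$. After changing $\theta$ by the differential of a compactly supported function, $\iota^*\theta$ is a positive multiple of $\lambda'$.

**Lemma 3.2.** *There are a constant $C$ and, for large $\rho$, a smooth family of embeddings $\iota_\rho$ of $\{\varphi'\le2\rho\}$ into a fixed compact subset of $X$, such that $\iota_\rho^*\theta=\lambda'/(C\rho)$.*

*Proof.* At a point $y\in X'$, the Liouville field $Z$ satisfies $Z\varphi'=|y|^2-|y^\perp|^2$, where $y^\perp$ is the component of $y$ normal to $X'$. The tangent direction of a semialgebraic path going to infinity approaches the radial direction. By curve selection, the semialgebraic function $r\mapsto\max_{|y|=r}|y^\perp|/r$ therefore tends to zero, and so it decays like a power of $r$.

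Consequently the time $T$ flow of $\{\varphi'\le R_0\}$ contains $\{\varphi'\le c\,e^T\}$ for some $c>0$. Compose $\iota$ with the time $-T$ flow, where $2\rho=c\,e^T$. ∎

We identify $\{\varphi'\le\rho\}$ with its image, and regard $\varphi'$ as larger than $\rho$ on the rest of $M$. Choose a smooth family of tame structures $J_\rho$ on $M$ which equal $J'$ on $\{\varphi'\le\rho\}$ and equal $J$ outside a fixed compact subset of $X$.

Fix general points $z_i$ at mutual distance greater than $2$. By Fubini's theorem, we can choose a generic $p'\in X'$ such that $p=\iota_\rho(p')$ is generic in $X$ for almost every $\rho$.

Let $u$ be a $J_\rho$-holomorphic curve whose poles have total weight $w$. Let $s<\rho$ be a regular value of $\varphi'\circ u$, larger than its values on the boundary of the domain. Put
$$H_s=\{\varphi'\circ u\ge s\},\qquad F(s)=-\int_{\partial H_s}u^*d^c\log\varphi'=-\frac{C\rho}{s}\int_{\partial H_s}u^*\theta .$$
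Each boundary component contributes nonnegatively to the *flux* $F(s)$. By (3.1), every component of $H_s$ therefore contains a pole, and $F(s)\le C\rho w/s$. The flux is nondecreasing because $\log\varphi'$ is plurisubharmonic. Letting $s\to\rho$ gives $F\le Cw$.

For $s_0<s$, truncate $\log(\varphi'\circ u/s_0)/\log(s/s_0)$ to the interval $[0,1]$. By the coarea formula, the resulting function has Dirichlet energy at most
$$4\pi F(s)/\log(s/s_0).\tag{3.2}$$
We combine this with Grötzsch's estimate [A]. It says that a function on the unit disc which vanishes on the boundary, and equals $1$ on a continuum containing $0$ and $z$, has energy at least $2\pi/\log(4/|z|)$.

**Lemma 3.3.**

*(a) For each $F_0$ there is an $s_1$ such that no holomorphic disc in $X'$ through $p'$ has boundary on a level $\varphi'=s\ge s_1$ and flux at most $F_0$.*

*(b) Let $u$ be a $J_\rho$-holomorphic disc with $\varphi'\circ u<s_0$ on the unit circle, whose only possible pole is at $0$ and has weight at most $w$. Then $\varphi'(u(z))\le s_0(4/|z|)^{2Cw}$ whenever the right side is less than $\rho$.*

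*(c) For each $E$ there is an $s_2$ with the following property. If $\rho>s_2$, every $J_\rho$-holomorphic sphere of area at most $E$, with $u(\infty)=p$ and poles among the $z_i$, satisfies $\varphi'\circ u\le s_2$ outside the discs $|z-z_i|<\frac12$.*

*Proof.* (b) If $\varphi'(u(z))>s$, then $H_s$ joins $z$ to $0$. Now compare (3.2) with Grötzsch's estimate.

(a) Suppose that there are such discs $u_j$, centred at $p'$, with levels tending to infinity. Put $s_0=\varphi'(p')+1$, and rescale the domains so that the maximum of $\varphi'\circ u_j$ on $|z|\le1$ equals $s_0$. By the maximum principle, each component of a superlevel set reaches the boundary of the domain. After an inversion, the argument for (b) gives
$$\varphi'(u_j(z))\le s_0(4|z|)^{2F_0}\qquad(|z|\ge1).$$
Hence the radii of the domains tend to infinity, and a subsequence converges to a nonconstant polynomial map through $p'$. This contradicts Lemma 2.3.

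(c) We may assume that $u$ is nonconstant. Apply (a) with $F_0=CE$, and take a regular value $s_0\in[s_1,s_1+1]$. The component of $\{\varphi'\circ u\le s_0\}$ containing $\infty$ is neither a disc nor the whole sphere. It therefore separates two of the $z_i$, so its spherical diameter is bounded below.

A component of $H_s$ which leaves the discs $|z-z_i|<\frac12$ also has diameter bounded below, since it contains a pole. The capacity between two such continua in the sphere is bounded below. So (3.2) bounds $s$. ∎

### 3.3. Compactness

Fix types $v_1,\dots,v_k$ and put $E=\sum w(v_i)$.

**Lemma 3.4.** *Let $\rho$ be large in terms of $E$. Consider a sequence of solutions on $\mathbb P^1$, for a convergent sequence of data equal to $(J_\rho,0)$ near $\infty$. The marked points may move or collide in the region where the data equal $(J,0)$. Then a subsequence converges smoothly, away from the limits of the marked points, to a map into $X$. The weight of each limiting pole is at most the total weight of the poles converging to it.*

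*Proof.* All the solutions have area $E$. By Gromov compactness, a subsequence converges away from finitely many points to a map $u:\mathbb P^1\to M$.

Suppose that $u$ maps into $D$. Then some small circle around $\infty$ is eventually mapped outside $\{\varphi'\le\rho\}$. For a regular value $s\in[\rho/2,\rho)$, the component of the sublevel set containing $\infty$ lies inside this circle. It is a disc, because a hole would have to contain a pole. Its flux is at most $2CE$, which contradicts Lemma 3.3(a).

So $u^{-1}(D)$ is finite. Apply (3.1) to a small disc around any point, before and after passing to the limit. The weight before the limit equals the weight after it, plus the area lost to bubbles. Both of these terms are nonnegative, and the remaining claims follow. ∎

The whole space of maps is therefore isolating for these data. Its count $I(v_1,\dots,v_k)\in\Lambda$ depends neither on the datum away from $\infty$ nor on the positions of the marked points.

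## 4. Two evaluations of the count

We first identify $I$ with the algebraic count in $X$. We then express it through the algebraic counts in $X'$.

### 4.1. Colliding and rotating the poles

**Proposition 4.1.** *If $p$ is generic in $X$, then $I(v_1,\dots,v_k)=N^b_X(v_1,\dots,v_k)$.*

*Proof.* Put the poles at $\sigma z_i$, where $\sigma\ne0$ is small. Choose $J_z$ to depend only on $|z|$, with $J_z=J$ near $\{|z|\le1\}$ and $J_z=J_\rho$ for $|z|\ge2$. We use terms $\nu$ supported in $1<|z|<2$, and we specify open sets of maps by restricting to $|z|\ge1$.

*Step 1: solutions near the constant map.* Let $\mathcal U_*$ be a small rotation-invariant neighbourhood of the constant map $p$. Consider solutions in $\overline{\mathcal U}_*$ with $\sigma\to0$ and $\nu\to0$. By local properness, a subsequence converges. Its loop on $|z|=1$ lies in some $\mathcal P_N$ and is close to the constant loop, which is $N$-good. So the limit has no pole. It is then a pseudoholomorphic sphere in the exact manifold $X$, and hence is constant.

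This argument is uniform along a homotopy from $J_z$ to the constant family $J$. Thus $\mathcal U_*$ is isolating throughout the homotopy when $\sigma$ is small.

For the datum $(J,0)$, the solutions are the maps $u(z/\sigma)$, where $u$ is one of the curves counted by $N_X$. They all lie in $\mathcal U_*$ for small $\sigma$. They are regular of index zero and have sign $+1$, by Lemma 2.3. By Lemma 2.4, no curve of other types is a limit of perturbed solutions. Hence $\#\mathcal U_*=N_X^b$.

*Step 2: the remaining solutions.* Let $\ell>E$ be a prime, and let $\mathbb Z/\ell$ act by rotating the domain. Choose a small invariant term $\nu_0$. Let $\mathcal K$ be the set of limits, as $\sigma\to0$ and $\nu\to\nu_0$, of index zero solutions outside $\mathcal U_*$. It is invariant, it is compact by Lemma 3.4, and it is disjoint from $\overline{\mathcal U}_*$ by Step 1.

The action on $\mathcal K$ is free. Indeed, a fixed map has a pole at $0$ whose order is divisible by $\ell$ and at most $E$. So it has no pole and zero area. As $\nu_0$ is small, it lies in $\mathcal U_*$.

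If a map $u$ solving the equation is not fixed, unique continuation shows that its values at the $\ell$ rotates of a general $z$ are distinct. Invariant perturbations therefore suffice for transversality at $u$. By Corollary 2.2(b), each element of $\mathcal K$ solves one of countably many Fredholm problems of index at most zero. So $\mathcal K$ is countable for generic invariant $\nu_0$.

A countable compact metric space is totally disconnected. Hence $\mathcal K$ is covered by the $\ell$ rotates of an open set $\mathcal U_0$, whose closures are disjoint from each other and from $\overline{\mathcal U}_*$. For small $\sigma$ these sets are isolating, and together with $\mathcal U_*$ they contain all index zero solutions.

Rotation identifies the count in a rotate of $\mathcal U_0$ at $\sigma$ with the count in $\mathcal U_0$ at a rotate of $\sigma$. The latter equals the count in $\mathcal U_0$ at $\sigma$, by homotopy invariance along the circle of radius $|\sigma|$. Therefore
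$$I=N_X^b+\ell\cdot\#\mathcal U_0 .$$
Since $\ell$ is an arbitrarily large prime, $I=N^b_X$. ∎

### 4.2. The local coefficients

On the unit disc, let $J^{\rho,\epsilon}_z$ equal $J$ for $|z|\le\epsilon$ and $J_\rho$ for $|z|\ge2\epsilon$, with an interpolation depending only on $\rho$ and $z/\epsilon$. We consider $k$ such discs, the $i$-th having type $v_i$ at $0$. Perturbations are supported in $\epsilon<|z|<2\epsilon$.

Fix $N\ge C\max w(v_i)$. Let $\gamma=(\gamma_1,\dots,\gamma_k)$ be a tuple of $N$-good loops $\gamma_i\in C'_{v_i'}\subset\mathcal LX'$. A *slice* at $\gamma$ is a germ of complex submanifold of $(\mathcal LX')^k$ whose tangent space is complementary to that of $\prod C'_{v_i'}$.

In a chart $x$, each $C'_{v'_i}$ has finite codimension in $z^{-N}\mathcal O^n$. So there are holomorphic coordinates $(e,f)$, centred at $\gamma$, in which $\prod C'_{v_i'}=\{e=0\}$. Here $e$ consists of the Fourier modes of $x$ below $-N$, together with finitely many further functions. A slice is a graph
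$$\mathcal S_g=\{f=g(e),\ |e|\le\delta\}.$$
By goodness, for small $\delta$ it meets $(\mathcal P'_N)^k$ only at $e=0$.

We require the tuple of boundary loops of a solution to lie in $\mathcal S_g$. This condition is Fredholm, because the boundary values of linearized solutions form a compact perturbation of the tangent space to $\prod C'_{v'_i}$, up to finite dimension. In the weight of a disc we include the integral of $b$ over a short cylinder from its boundary to $\gamma_i$. The weight is then locally constant.

**Lemma 4.2.** *For all large $\rho$, and all $\epsilon$ small in terms of $\rho$, the set $\{|e|<\delta\}$ is isolating. The bounds are uniform in compact families of slices, and the bound on $\epsilon$ is locally uniform in $\rho$. If $w(v_i')>Cw(v_i)$ for some $i$, the count is zero.*

*Proof.* The boundary loops are bounded in $H^{3/2}$ and lie in some $\{\varphi'<s_0\}$. By (3.1) the areas are bounded.

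First keep $\rho$ bounded, and consider solutions with $\nu\to0$ and with $\epsilon$ either fixed or tending to zero. Each component of $\{\varphi'\circ u>s_0+1\}$ meets $\{|z|\le2\epsilon\}$. The truncation of $\varphi'\circ u$ to $[s_0,s_0+1]$ has bounded Dirichlet energy, so these components stay a definite distance from the unit circle. Hence the solutions are $J'$-holomorphic and uniformly bounded on a fixed collar of the boundary.

Their negative Fourier modes therefore decay at a uniform exponential rate. So $e$ lies in a compact set, and so does $f=g(e)$. A subsequence of the boundary loops thus converges in $\mathcal S_g$. Gromov compactness and (3.1) apply in the interior as in Lemma 3.4, and the collar prevents the limit from lying in $D$. The limiting discs have poles only at $0$, of weights at most $w(v_i)$. If $\epsilon\to0$, they are $J_\rho$-holomorphic.

It remains to exclude limits with $|e|\ge\delta/2$. If the lemma failed, the preceding argument would produce tuples of $J_{\rho_j}$-holomorphic discs with $\rho_j\to\infty$, with boundary in $\mathcal S_g$, and with $|e|\ge\delta/2$. By Lemma 3.3(b), a subsequence converges to meromorphic discs in $X'$ with pole orders at most $Cw(v_i)$. The boundary loops converge in $\mathcal S_g$ as before. The limit lies in $(\mathcal P_N')^k$, so it has $e=0$, a contradiction.

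The same argument shows that the existence of any solutions forces $w(v_i')\le Cw(v_i)$. ∎

Take $k=1$, and write $c_v(\gamma)$ for the count. It does not depend on the slice, by the homotopy $\mathcal S_{\tau g}$, $0\le\tau\le1$. If $\gamma$ moves along a path of good loops, the count is multiplied by $t^a$, where $a$ is the integral of $b$ over the cylinder swept out. This factor is independent of $v$.

When $b=0$, homotopy invariance shows that $c_v(\gamma)$ is also independent of large $\rho$ and small $\epsilon$. By Corollary 2.2 it is then an integer $c_v^{v'}$, depending only on $v$ and on the type $v'$ of $\gamma$. We set $c_v^{v'}=0$ if there are no good loops of type $v'$.

### 4.3. Proof of Theorem 1.1

**Theorem 4.3.** *Formula (1.1) holds with the integers $c_v^{v'}$ just defined. Moreover, for every $b$ and $R$, the rank over $\operatorname{Frac}\Lambda$ of the matrix*
$$\big(N_X^b(v_1,v_2)\big)_{w(v_1),\,w(v_2)\le R}$$
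*is at most the number of types $v'$ with $w(v')\le CR$ and $N_{X'}(v',\cdot)\not\equiv0$.*

*Proof.* Compute $I$ with the datum which equals $J^{\rho,\epsilon}$ on the unit disc $\Delta_i$ around each $z_i$, and equals $J_\rho$ elsewhere.

As $\epsilon\to0$, the proof of Lemma 3.4 shows that solutions subconverge to $J_\rho$-holomorphic spheres with poles of weight at most $w(v_i)$ at $z_i$. As $\rho\to\infty$, Lemma 3.3(b) and (c) show that these spheres subconverge to algebraic curves through $p'$ in $X'$, with pole orders at most $Cw(v_i)$. There are finitely many such curves $u$. For large $\rho$ and small $\epsilon$, the count $I$ is therefore a sum of counts in small neighbourhoods of their restrictions to $S_0=\mathbb P^1\setminus\bigcup\operatorname{int}\Delta_i$.

Fix one such $u$. Let $v_i'$ be its types and let $\gamma_i=u|_{\partial\Delta_i}$. These loops are good by Lemma 2.4. The boundary values of holomorphic maps $S_0\to X'$ which are near $u$ and send $\infty$ to $p'$ form a complex submanifold of $(\mathcal LX')^k$. This submanifold is a slice $\mathcal S_g$, because
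$$H^0\big(u^*T'_{\log}(-\infty)\big)=H^1\big(u^*T'_{\log}(-\infty)\big)=0$$
by Lemma 2.3.

Solutions on $\mathbb P^1$ near $u$ are exactly the tuples of solutions on the $\Delta_i$ with boundary in $\mathcal S_g$. This identification preserves kernels, cokernels and orientations. The homotopy $\mathcal S_{\tau g}$ turns $\mathcal S_g$ into a product of slices. By Lemmas 3.1 and 4.2, the contribution of $u$ is therefore
$$t^{\int_{S_0}u^*b}\,\prod_ic_{v_i}(\gamma_i).\tag{4.1}$$
Choose $\rho$ so that $p$ is generic in $X$, and apply Proposition 4.1. Summing (4.1) over $u$ with $b=0$ gives (1.1).

For the second assertion, only finitely many types and curves are involved, so one choice of $\rho$ and $\epsilon$ serves for all of them. Fix one good loop of each type $v'$ that occurs. Join the other loops of that type to it by paths of good loops, enlarging $\rho$ if necessary. Then (4.1) expresses the matrix as $cGc^{\mathsf T}$, where $G$ is a square matrix indexed by the types in the statement. ∎

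## 5. Applications to logarithmic Kodaira dimension

We compare two estimates for the rank in Theorem 4.3. The Iitaka fibration of $X'$ gives an upper bound, and a torus fibration on $X$ gives a lower bound.

### 5.1. Torus fibrations

Let $\Phi$ be the rational map defined by a sufficiently divisible multiple of $K_{M'}+D'$. Call a stratum of $(M',D')$ *essential* if it is not contained in the base locus and its image under $\Phi$ has dimension $\bar\kappa(X')$. Let $r'$ be the largest codimension of an essential stratum. Clearly $r'\le n-\bar\kappa(X')$.

**Lemma 5.1.** *If $N_{X'}(v_1',\dots,v_k')\neq0$, then every $Z_{v_i'}$ is essential.*

*Proof.* By Lemma 2.3, $K_{M'}+D'$ is trivial along each curve $u_{p'}$, so its pluricanonical sections are constant there. Hence $u_{p'}$ avoids the base locus, and $\Phi\circ u_{p'}$ is the constant $\Phi(p')$. Now evaluate at $z_i$ and let $p'$ vary in an open set. ∎

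**Theorem 5.2.** *Suppose that $X'\rightsquigarrow X$ and that both varieties have $\bar\kappa\ge0$. If $X$ has a torus fibration of rank $\tau$, then $\tau\le r'\le n-\bar\kappa(X')$.*

*Proof.* By Theorem 4.3 and Lemma 5.1, the matrix $N_X^b(v_1,v_2)$ on types of weight at most $R$ has rank $O(R^{r'})$. We find a class $b$ for which its rank is at least a positive multiple of $R^\tau$.

Let $U\to B$ be the fibration. Shrink $B$ to an affine variety, and then remove the loci where a member of a finite set of coordinate functions equals $0$ or $1$. Now every morphism $\mathbb C^*\to B$ is constant. Also $U$ is affine, so $X\setminus U$ is a divisor. Let $\bar E$ be its closure in $M$, and let $b$ represent the Poincaré dual of $\bar E$.

A type $v$ defines a monomial valuation, which we also denote by $v$. The leading coefficient of $u_p$ at $z_i$ is a point of the normal torus bundle of $Z_{v_i}$. It depends on $p$ by a local biholomorphism, because $u_p^*T_{\log}$ is trivial. So for almost every $p$, the order of any given rational function or divisor along $u_p$ at $z_i$ is its value under $v_i$. It follows that
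$$t^{-v_1(\bar E)-v_2(\bar E)}\,N_X^b(v_1,v_2)$$
is a polynomial in $t$. Its constant term $N_U(v_1,v_2)$ counts the curves which send $\mathbb P^1\setminus\{z_1,z_2\}$ into $U$. It suffices to bound the rank of $N_U$ from below.

These curves lie in the fibre through $p$. They are therefore exactly the maps
$$u_\chi(z)=\Big(\frac{z-z_1}{z-z_2}\Big)^{\chi}\cdot p,\qquad\chi\in\mathbb Z^\tau .$$
If $v(\chi)$ is the type of $u_\chi$ at $z_1$, then its type at $z_2$ is $v(-\chi)$. The coordinates of $X$ restrict to Laurent polynomials on the fibre, so $w(v(\chi))=O(|\chi|)$.

The map $\chi\mapsto v(\chi)$ has fibres of bounded size. To see this, note that each torus coordinate $y_j$ on the trivializing cover satisfies an equation $\sum_lg_ly_j^l=0$ with $g_l\in\mathbb C(X)$. Along $u_\chi$, the minimum of the numbers $v(\chi)(g_l)+l\chi_j$ must be attained twice. Given $v(\chi)$, this leaves a bounded number of possibilities for $\chi_j$.

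Restrict $N_U$ to the types $v(\chi)$ with $|\chi|\le R$. The number of nonzero rows is at least a positive multiple of $R^\tau$, and each row and column has a bounded number of nonzero entries. A greedy choice of rows and columns gives an invertible diagonal submatrix whose size is at least a positive multiple of $R^\tau$. Hence $\tau\le r'$. ∎

Theorem 1.2 follows, since there is nothing to prove when $\bar\kappa(X')=-\infty$. So does the first assertion of Corollary 1.3. Symplectomorphic Liouville manifolds of finite type are exact symplectomorphic [CE, Lemma 11.2], and so are biholomorphic affine varieties [EG]. Either hypothesis gives embeddings in both directions, which proves the second assertion.

The intermediate inequality $\tau\le r'$ gives further obstructions. Suppose that $\bar\kappa(X)=0$ and that $X$ contains an open torus. Then every $X'\rightsquigarrow X$ with $\bar\kappa(X')\ge0$ has $\bar\kappa(X')=0$ and a zero-dimensional essential stratum. For $n\ge2$, this excludes the complement of a smooth anticanonical divisor in a Fano manifold.

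### 5.2. Iitaka fibres with smooth boundary

The counts can also detect the dimension of an Iitaka fibre whose boundary has no deeper strata.

**Corollary 5.3.** *Let $X=(\mathbb P^d\setminus\{Q=0\})\times B$, where $Q$ defines a smooth hypersurface of degree $d+1$, $d\ge2$, and $B$ is smooth, affine and of log general type. Then every smooth very affine $X'\rightsquigarrow X$ satisfies $\bar\kappa(X')\le\bar\kappa(X)=\dim B$.*

*Proof.* Let $v$ be the type of a transverse intersection with $\{Q=0\}$, and let $N_k=N_X(v,\dots,v)$ with $k$ entries. The curves counted are constant in $B$, and $N_k=0$ unless $k=(d+1)j$. In that case they are the vectors $f$ of polynomials of degree $j$, with fixed leading coefficient, such that $Q(f)=\prod(z-z_i)$.

The map from the lower coefficients of $f$ to those of $Q(f)$ is weighted homogeneous. Its zero fibre is a single point, by the last assertion of Lemma 2.3. Its degree is therefore the ratio of the products of the weights:
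$$N_k=\frac{((d+1)j)!}{(j!)^{d+1}} .$$

The Iitaka fibration of $X'$ is the quotient by the identity component of its stabilizer in the ambient torus [I]. This is a torus of dimension $d'=n-\bar\kappa(X')$. By the proof of Lemma 5.1, the curves through $p'$ lie in its orbit. They are thus the maps $\prod(z-z_i)^{\chi_i}\cdot p'$ with $\sum\chi_i=0$, and the type at $z_i$ depends only on $\chi_i$. Theorem 1.1 now gives a Laurent polynomial $W$ in $d'$ variables such that $N_k$ is the constant term of $W^k$.

The series $\sum N_ks^k$ is hypergeometric in $s^{d+1}$. In that variable it generates an irreducible local system of rank $d$, with a single unipotent Jordan block at $0$ [BH]. The pullback to the variable $s$ is semisimple and has a single block, so it is still irreducible.

On the other hand, this series is a period of the family of complements of the hypersurfaces $\{sW=1\}\subset(\mathbb C^*)^{d'}$. By the residue sequence, its local system is a subquotient of the middle cohomology of these hypersurfaces, which have dimension $d'-1$. By the monodromy theorem [K], irreducible subquotients of that cohomology have local Jordan blocks of size at most $d'$. Hence $d\le d'$. ∎
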